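\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\def\ff{\mathbf{f}}
\def\gg{\mathbf{g}}
\def\uu{\mathbf{u}}
\def\vv{\mathbf{v}}
\def\ww{\mathbf{w}}
\def\xx{\mathbf{x}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\Xcal{\mathcal{X}}
\def\Ocal{\mathcal{O}}
\def\Lcal{\mathcal{L}}
\def\Mcal{\mathcal{M}}
\def\la{\langle}
\def\ra{\rangle}

\title{Duality of $F$-Matrices and the Tits Alternative\\ for Cluster Modular Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Tits alternative for the cluster modular group of every skew-symmetrizable exchange matrix. Each subgroup either contains a nonabelian free group, or has a solvable subgroup whose index and derived length are bounded in terms of the rank. We also show that a finitely generated subgroup is virtually nilpotent unless one of its elements makes the degrees of $F$-polynomials grow exponentially. The proofs use the self-duality of the $F$-matrices to construct, for any cluster algebra, a substitute for the space of measured laminations.
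\end{abstract}

\section{Introduction}

A \emph{cluster algebra} \cite{fzi} is generated by the cluster variables, which are produced from an initial seed by mutations. The symmetries of this process form the \emph{cluster modular group} \cite{ass,fg09}. Mapping class groups of marked surfaces, braid group actions on Grassmannians \cite{fraser}, and Weyl groups of symmetrizable Kac--Moody algebras \cite{iio} all appear in this way.

Here is the definition in brief. Take a seed $(\xx,B)$ of rank $n$. If a sequence of mutations leads to a seed $(\xx',B)$ with the same exchange matrix after relabeling, then $\xx\mapsto\xx'$ is a birational transformation. These transformations form the group $\Gamma(B)$. Each of them has a $C$-matrix, but the $C$-matrices do not multiply, and $\Gamma(B)$ is not known to be linear.

It is a basic problem to find out how much of the structure of mapping class groups survives in $\Gamma(B)$. Ishibashi \cite{ish19} gave a version of the Nielsen--Thurston classification of individual elements, and Ishibashi and Kano \cite{ik} studied analogues of pseudo-Anosov classes. A fixed point theorem for finite subgroups was obtained in \cite{ish26}. For arbitrary subgroups, the first property to ask for is the \emph{Tits alternative}: every subgroup contains a nonabelian free group or is virtually solvable. It holds for linear groups in characteristic zero \cite{tits}, for mapping class groups \cite{ivanov,mccarthy}, and for finitely generated groups of birational transformations of the plane \cite{cantat}. To our knowledge, it was available for $\Gamma(B)$ only in cases where this group has been identified with a known one.

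In this paper, we prove it for every skew-symmetrizable $B$, in a uniform form (Theorem~\ref{thm:main}):
\begin{quote}
\emph{There is a constant $c(n)$ such that every subgroup of $\Gamma(B)$ either contains a nonabelian free group, or has a solvable subgroup of index and derived length at most $c(n)$.}
\end{quote}
No acyclicity, rank condition or reddening sequence is assumed. We also prove that a finitely generated subgroup is virtually nilpotent unless it has an element of exponential degree growth (Theorem~\ref{thm:lox}).

The classical proofs for mapping class groups use Thurston's space of measured laminations \cite{flp} and an induction on subsurfaces. A general cluster algebra has neither. Our starting point is the self-duality of the $F$-matrices, due to Fujiwara and Gyoda \cite{fg}. It yields a symmetric pairing on cluster variables, which is the symmetrized compatibility degree of Fu and Gyoda \cite{fug} and a special case of Cao's $F$-invariant \cite{cao}. We show that this pairing extends continuously to a cone with compact base, and that pairwise orthogonal elements of this cone span a space of dimension at most $2n$. The latter bound replaces the induction on subsurfaces. We then study rescaled limits of group elements. The use of limits of minimal rank is borrowed from the theory of linear semigroups (see \cite{ams}), and free subgroups are found by ping-pong as in \cite{tits}.

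The paper is organized as follows. In Section~\ref{sec2}, we recall the initial-seed mutations and construct the pairing and the cone. In Section~\ref{sec3}, we treat subgroups without and with exponential degree growth, and prove the main theorem. In Section~\ref{sec4}, we give further properties of subgroups.

\section{Initial-seed mutations and the pairing}\label{sec2}

\subsection{Seed mutations and cluster modular groups}

We follow the conventions of \cite{fziv,fg} and write $[b]_+=\max(b,0)$. A \emph{labeled seed} $(\xx,B)$ consists of a free generating tuple $\xx$ of the field $\QQ(x_1,\dots,x_n)$ and a skew-symmetrizable integer $n\times n$ matrix $B$. Its \emph{mutation in direction $k$} is given by
\begin{gather*}
b'_{ij}=\begin{cases}-b_{ij}&\text{if $k\in\{i,j\}$},\\ b_{ij}+[b_{ik}]_+b_{kj}+b_{ik}[-b_{kj}]_+&\text{otherwise},\end{cases}
\qquad
x_kx'_k=\prod_ix_i^{[b_{ik}]_+}+\prod_ix_i^{[-b_{ik}]_+},
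\end{gather*}
and $x'_j=x_j$ for $j\ne k$. We fix a cluster pattern $t\mapsto(\xx_t,B_t)$ on the $n$-regular tree $\TT_n$, with initial seed $(\xx,B)$ at $t_0$. Let $\Xcal$ be the set of all cluster variables. Let $\Ocal\subset\Xcal$ consist of $x_1,\dots,x_n$ and the $n$ variables $x'_k$ obtained from the initial seed by one mutation.

\begin{Definition}[\cite{ass,fg09}]
The \emph{cluster modular group} $\Gamma(B)$ consists of the automorphisms $\gamma$ of $\QQ(x_1,\dots,x_n)$ for which there are $t\in\TT_n$ and a permutation $\sigma$ with $\gamma(x_i)=x_{\sigma(i);t}$ and $b_{\sigma(i)\sigma(j);t}=b_{ij}$ for all $i,j$.
\end{Definition}

An element of $\Gamma(B)$ permutes $\Xcal$. Up to relabeling, it also permutes the seeds, preserves their exchange matrices, and commutes with mutations.

Let $D=\operatorname{diag}(d_1,\dots,d_n)$ be the skew-symmetrizer of $B$ whose entries are positive integers with greatest common divisor $1$ on each indecomposable block. Thus $d_ib_{ij}=-d_jb_{ji}$. The same matrix $D$ has this property for every $B_t$. By uniqueness, it is preserved by the permutations $\sigma$ above.

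\subsection{Initial-seed mutations of $\gg$-vectors and $\ff$-vectors}

For $x\in\Xcal$ and $t\in\TT_n$, let $\gg_t(x)$ and $F_{x;t}(y_1,\dots,y_n)$ be the $\gg$-vector and the $F$-polynomial of $x$ when $t$ is taken as the initial vertex \cite{fziv}. They depend only on $x$ and $t$, since equalities between cluster variables are independent of the coefficients \cite[Proposition~6.1]{cl}. We have $x=\xx_t^{\gg_t(x)}F_{x;t}(\hat y_1,\dots,\hat y_n)$ with $\hat y_j=\prod_ix_{i;t}^{b_{ij;t}}$. The polynomial $F_{x;t}$ has nonnegative coefficients and constant term $1$ \cite{ghkk}.

The \emph{$\ff$-vector} $\ff_t(x)$ lists the degrees of $F_{x;t}$ in $y_1,\dots,y_n$. These vectors are the columns of the $F$-matrices. We set
\begin{gather*}
\bar\gg_t(x)=\gg_t(x)+B_t\ff_t(x),\qquad \vv_t(x)=(\gg_t(x),\ff_t(x))\in\ZZ^{2n},\qquad \vv(x)=\vv_{t_0}(x).
\end{gather*}

\begin{Proposition}[{\cite[Theorems 2.8, 3.7 and Propositions 3.4, 3.6, 3.9]{fg}}]\label{pr:known}\quad
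\begin{enumerate}
\item[$(1)$] In the cluster pattern $t\mapsto(\xx_t,-B_t)$, the $\gg$-vector and the $\ff$-vector of $x$ at $t$ are $\bar\gg_t(x)$ and $\ff_t(x)$.
\item[$(2)$] Let $t$ and $t'$ be joined by an edge labeled $k$, and let $B_t=(b_{ij})$. Denote the data of $x$ at $t$ and $t'$ without and with primes. For $\varepsilon\in\{\pm1\}$ and $j\ne k$, we have
\begin{gather}
g'_k=-g_k,\qquad g'_j=g_j+[\varepsilon b_{jk}]_+g_k+b_{jk}[-\varepsilon g_k]_+,\label{eq:g}\\
f'_k=-f_k+\sum_i[\varepsilon b_{ki}]_+f_i+[\varepsilon g_k]_++[-\varepsilon\bar g_k]_+,\qquad f'_j=f_j,\label{eq:f}\\
F'(y_1,\dots,y_n)=(1+y_k)^{g_k}y_k^{[-g_k]_+}F(y^\circ_1,\dots,y^\circ_n),\label{eq:F}
\end{gather}
where $y^\circ_k=y_k^{-1}$ and $y^\circ_j=y_jy_k^{[-b_{kj}]_+}(1+y_k)^{b_{kj}}$.
\end{enumerate}
\end{Proposition}

By \eqref{eq:g} and \eqref{eq:f}, the vector $\vv_t(x)$ is the image of $\vv(x)$ under a continuous, positively homogeneous, piecewise linear map of $\RR^{2n}$ which does not depend on $x$. In particular, \emph{the map $x\mapsto\vv(x)$ is injective}. Indeed, if $\vv(x)=\vv(x_{k;t})$, then $\gg_t(x)$ is the $k$th unit vector and $\ff_t(x)=0$, so $x=x_{k;t}$.

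For a polynomial $F$ and $\uu\in\RR^n$, we put
\begin{gather*}
F[\uu]=\max\{\mathbf e^TD\uu\mid\text{the monomial $\mathbf y^{\mathbf e}$ occurs in $F$}\}.
\end{gather*}
In the next proposition, the symmetry of \eqref{eq:p1} is the self-duality of the $F$-matrices \cite[Theorem~3.10]{fg}, in the form given in \cite{fug}. Formula \eqref{eq:p2} is due to Cao \cite{cao}. We include their proofs, because the same calculation gives \eqref{eq:p3} and \eqref{eq:sign}.

\begin{Proposition}\label{pr:pairing}
There is a symmetric $\Gamma(B)$-invariant function $\la\ ,\ \ra\colon\Xcal\times\Xcal\to\ZZ_{\ge0}$ such that, for all $x,z\in\Xcal$, all $t$ and all $k$,
\begin{gather}
\la x_{k;t},z\ra=d_kf_{k;t}(z),\label{eq:p1}\\
\la x,z\ra=F_{x;t}[\gg_t(z)]+F_{z;t}[\gg_t(x)],\label{eq:p2}\\
\la x,z\ra=\gg_t(x)^TD\ff_t(z)+F_{x;t}[\gg_t(z)]+F_{x;t}[-\bar\gg_t(z)],\label{eq:p3}\\
g_{k;t}(x)\,g_{k;t}(z)\ge-\la x,z\ra,\qquad \bar g_{k;t}(x)\,\bar g_{k;t}(z)\ge-\la x,z\ra.\label{eq:sign}
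\end{gather}
\end{Proposition}

\begin{proof}
Consider an edge from $t$ to $t'$ labeled $k$, and put $a=g_{k;t}(x)$. Let $\uu\mapsto\uu'$ be the map of $\RR^n$ given by \eqref{eq:g}. In \eqref{eq:F}, substitute $y_j=q^{d_ju'_j}$ and let $q\to+\infty$. Then $\log_qy_j^\circ\to d_ju_j$ for all $j$. Since the coefficients of the $F$-polynomials are nonnegative, we get
\begin{gather}\label{eq:flux}
F_{x;t'}[\uu']-F_{x;t}[\uu]=d_k\big(a[-u_k]_+-[-a]_+u_k\big).
\end{gather}
The right hand side is skew-symmetric in $a$ and $u_k$. Hence the right hand side of \eqref{eq:p2} is independent of $t$, and we take it as the definition. It is symmetric and $\Gamma(B)$-invariant. Both of its terms are nonnegative, as the constant terms are $1$. Evaluating it at a seed containing $x$ gives \eqref{eq:p1}.

Suppose that $a<0<g_{k;t}(z)$. Then \eqref{eq:flux} for $\uu=\gg_t(z)$ gives $F_{x;t}[\gg_t(z)]\ge d_k|a|g_{k;t}(z)$. This proves the first inequality of \eqref{eq:sign}. The second is the first one for $-B$, because the pairings for $B$ and $-B$ coincide by \eqref{eq:p1} and Proposition~\ref{pr:known}(1).

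It remains to prove \eqref{eq:p3}. Write $\gg,\bar\gg,\ff$ for the vectors of $z$ at $t$. By \eqref{eq:g} for $-B$, the vector $-\bar\gg$ also transforms by $\uu\mapsto\uu'$. So, by \eqref{eq:flux}, the second and third terms of \eqref{eq:p3} increase along the edge by
\begin{gather*}
d_k\big(a[-g_k]_+-[-a]_+g_k\big)\qquad\text{and}\qquad d_k\big(a[\bar g_k]_++[-a]_+\bar g_k\big).
\end{gather*}
By \eqref{eq:g} with $\varepsilon=1$ and \eqref{eq:f} with $\varepsilon=-1$, the first term increases by
\begin{gather*}
-d_k\big([-a]_+(B_t\ff)_k+a[-g_k]_++a[\bar g_k]_+\big).
\end{gather*}
These three numbers add up to $0$. Thus the right hand side of \eqref{eq:p3} is independent of $t$. At a seed containing $x$, it equals $\la x,z\ra$ by \eqref{eq:p1}.
\end{proof}

\subsection{Completion of the set of cluster variables}

Let $\RR^\Xcal$ be the space of real functions on $\Xcal$ with the topology of pointwise convergence. It is metrizable, and $\Gamma(B)$ acts on it linearly by $(\gamma z)(x)=z(\gamma^{-1}x)$. For $x\in\Xcal$, we denote the function $\la x,\cdot\,\ra\in\RR^\Xcal$ also by $x$.

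\begin{Definition}
Let $\Mcal\subset\RR^\Xcal$ be the closure of $\{sx\mid s\ge0,\ x\in\Xcal\}$, and let $V$ be its linear span. For $z\in\Mcal$, we put $N(z)=\sum_{o\in\Ocal}z(o)$.
\end{Definition}

We write $|\cdot|$ for the Euclidean norm. The letter $K$ denotes positive constants which may change from line to line.

\begin{Theorem}\label{thm:cone}\quad
\begin{enumerate}
\item[$(1)$] The function $N$ is positive on $\Mcal\setminus\{0\}$, and $\{z\in\Mcal\mid N(z)\le1\}$ is compact. For $x\in\Xcal$, we have $K^{-1}|\vv(x)|\le N(x)\le K|\vv(x)|$.
\item[$(2)$] The pairing extends to a $\Gamma(B)$-invariant symmetric bilinear form on $V$ which is continuous on $\Mcal\times\Mcal$. We have $\la z,x\ra=z(x)$ for $z\in V$, $x\in\Xcal$, and $0\le\la z,w\ra\le KN(z)N(w)$ for $z,w\in\Mcal$.
\item[$(3)$] Call a subset $A\subset\Mcal$ \emph{compatible} if $\la z,w\ra=0$ for all $z,w\in A$. Then a compatible set spans a space of dimension at most $2n$.
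\end{enumerate}
\end{Theorem}

\begin{proof}
Let $\Lcal\subset\RR^{2n}$ be the closure of $\Lcal_0=\{s\vv(x)\mid s\ge0,\ x\in\Xcal\}$. By \eqref{eq:p3} at $t_0$, we have $\la x,z\ra=I_x(\vv(z))$, where
\begin{gather*}
I_x(\gg,\ff)=\gg_{t_0}(x)^TD\ff+F_{x;t_0}[\gg]+F_{x;t_0}[-\gg-B\ff].
\end{gather*}
The exponent vectors of $F_{x;t_0}$ lie between $0$ and $\ff_{t_0}(x)$. Hence $I_x$ is positively homogeneous and Lipschitz with constant $K|\vv(x)|$, where $K$ does not depend on $x$. Put $\la s\vv(x),s'\vv(z)\ra=ss'\la x,z\ra$. Then
\begin{gather*}
|\la\vv,\ww\ra-\la\vv,\ww'\ra|\le K|\vv|\,|\ww-\ww'|\qquad(\vv,\ww,\ww'\in\Lcal_0).
\end{gather*}
By symmetry, the same estimate holds in the first argument. So this function is well defined on $\Lcal_0\times\Lcal_0$ and extends continuously to $\Lcal\times\Lcal$.

(1) Define a continuous map $p\colon\Lcal\to\RR^\Xcal$ by $p(\vv)(x)=I_x(\vv)$. The two cases of \eqref{eq:f} give $f_k+f'_k\ge|g_k|$ for every cluster variable. Together with \eqref{eq:p1} and continuity, this gives $K^{-1}|\vv|\le N(p(\vv))\le K|\vv|$ on $\Lcal$. Hence $p$ is proper and its image is $\Mcal$. The assertions follow.

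(2) If $\sum_ia_ip(\vv_i)=0$, then $\sum_ia_i\la\vv_i,\cdot\,\ra$ vanishes on $\Lcal_0$, and therefore on $\Lcal$. Thus $\la p(\vv),p(\ww)\ra=\la\vv,\ww\ra$ defines a symmetric bilinear form on $V$. It is continuous on $\Mcal\times\Mcal$ because $p$ is proper and surjective. The remaining assertions follow by continuity.

(3) For $\vv\in\Lcal$, define $\vv_t=(\gg_t,\ff_t)$ and $\bar\gg_t=\gg_t+B_t\ff_t$ by \eqref{eq:g} and \eqref{eq:f}, starting from $\vv_{t_0}=\vv$. By continuity, \eqref{eq:p1} and \eqref{eq:sign} hold on $\Lcal$. Hence none of the functions $g_{k;t}$, $\bar g_{k;t}$ takes both a positive and a negative value on $p^{-1}(A)$. On this set, each of the maps \eqref{eq:g}, \eqref{eq:f} therefore agrees with a linear map. So each value $p(\vv)(x_{k;t})=d_kf_{k;t}$ is given by a linear function of $\vv\in p^{-1}(A)$. Thus $A$ lies in the image of a linear map $\RR^{2n}\to\RR^\Xcal$.
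\end{proof}

\section{Subgroups of cluster modular groups}\label{sec3}

For $\gamma\in\Gamma(B)$, we define its \emph{degree} by
\begin{gather*}
\|\gamma\|=\max\{N(\gamma z)\mid z\in\Mcal,\ N(z)=1\}.
\end{gather*}
It is submultiplicative. Since $N(\gamma z)=\sum_{o\in\Ocal}\la z,\gamma^{-1}o\ra$, Theorem~\ref{thm:cone} gives
\begin{gather}\label{eq:deg}
K^{-1}\|\gamma\|\le\sum_{o,o'\in\Ocal}\la o,\gamma o'\ra=\sum_{o\in\Ocal}N(\gamma o)\le K\|\gamma\|.
\end{gather}
Thus $\|\gamma\|$ measures the degrees of the $F$-polynomials of $\gamma\Ocal$ with respect to the initial seed and its neighbors.

In Sections~\ref{sec:poly} and~\ref{sec:exp}, let $H\subset\Gamma(B)$ be a subgroup generated by a finite set $S$ with $1\in S=S^{-1}$. Constants may depend on $B$ and $S$. We put
\begin{gather*}
\delta(L)=\max_{\gamma\in S^L}\|\gamma\|,\qquad\lambda=\lim_{L\to\infty}\delta(L)^{1/L}.
\end{gather*}
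Since $\delta(L+L')\le\delta(L)\delta(L')$, the limit exists and $\delta(L)\ge\lambda^L\ge1$.

\subsection{Subgroups without exponential degree growth}\label{sec:poly}

We first show that subexponential degree growth is polynomial. The reason is that, by \eqref{eq:sign}, the action of $H$ is linear up to an error of the size of a square root.

\begin{Lemma}\label{lem:linear}
For a finite family of real $m\times m$ matrices $M_s$, there are a common invariant subspace $W\subset\RR^m$ and an integer $j\ge1$ with the following properties.
\begin{enumerate}
\item[$(1)$] Products of at most $L$ of the matrices have norm $O(L^{m-1})$ on $W$.
\item[$(2)$] For each $\uu\in\RR^m/W$, there is a product $M$ of at most $j$ of the matrices with $|M\uu|\ge3|\uu|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $W_0=0$. Let $W_{i+1}/W_i$ consist of the vectors of $\RR^m/W_i$ whose orbit under the semigroup generated by the $M_s$ is bounded. This is an invariant subspace, on which the semigroup is bounded. The chain stabilizes at a subspace $W$. On $W$, the matrices are block triangular with at most $m$ diagonal blocks, and the products of each diagonal block are bounded. This gives (1). Every nonzero vector of $\RR^m/W$ has an unbounded orbit, so (2) follows from the compactness of the unit sphere.
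\end{proof}

\begin{Proposition}\label{pr:poly}
If $\lambda=1$, then $\delta(L)=O(L^{8n})$, and $H$ is virtually nilpotent of Hirsch length at most $16n^3$.
\end{Proposition}

\begin{proof}
Put $X_l=S^l\Ocal\subset\Xcal$. By \eqref{eq:deg} and Theorem~\ref{thm:cone}(1), the numbers $\delta(l)$ and $\max_{x\in X_l}|\vv(x)|$ agree up to a bounded factor. Fix a large $L$. No constant below depends on $L$.

For $\gamma,\gamma'\in S^L$ and $o,o'\in\Ocal$, we have $\la\gamma o,\gamma'o'\ra\le N(\gamma^{-1}\gamma'o')$. Hence the pairing on $X_L$ is bounded by $\Delta^2$, where $\Delta=K\delta(2L)^{1/2}\ge1$. Let $a$ be one of the functions $g_{k;t}$, $\bar g_{k;t}$. By \eqref{eq:sign}, it cannot take both a value $>\Delta$ and a value $<-\Delta$ on $X_L$. So there is a sign $\varepsilon_a$ such that, on $X_L$,
\begin{gather*}
0\le[-\varepsilon_aa]_+\le\Delta,\qquad 0\le[\varepsilon_aa]_+-\varepsilon_aa\le\Delta.
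\end{gather*}
For each $s\in S$, fix a vertex $t$ whose seed is the image of the initial seed under $s^{-1}$, up to relabeling. Then $\vv(sx)$ is obtained from $\vv_t(x)$ by a permutation of coordinates. Along the path from $t_0$ to $t$, replace $[-\varepsilon_aa]_+$ by $0$ and $[\varepsilon_aa]_+$ by $\varepsilon_aa$ in \eqref{eq:g} and \eqref{eq:f}. We obtain $2n\times2n$ matrices $M_s$ with
\begin{gather}\label{eq:almost}
|\vv(sx)-M_s\vv(x)|\le K\Delta\qquad(s\in S,\ x\in X_L).
\end{gather}
Only finitely many signs are involved, so only finitely many families $(M_s)$ occur as $L$ varies. We apply Lemma~\ref{lem:linear}, with $j$ and the implied constant chosen uniformly for these families.

Let $r(x)$ be the distance from $\vv(x)$ to $W$. By \eqref{eq:almost} and Lemma~\ref{lem:linear}(2), there is $K_1$ such that each $x\in X_{L-j}$ admits $\gamma\in S^j$ with $r(\gamma x)\ge3r(x)-K_1\Delta$. If $r(x)\ge K_1\Delta$, then $r(\gamma x)\ge2r(x)$. Let $q\ge1$ satisfy $qj\le L$. For $x\in X_{L-qj}$, this doubling can be repeated $q$ times inside $X_L$, where $r\le K\delta(L)$. Therefore
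\begin{gather*}
r(x)\le K\eta\quad(x\in X_{L-qj}),\qquad\text{where }\eta=\Delta+2^{-q}\delta(L).
\end{gather*}
Let $\ww(x)$ be the orthogonal projection of $\vv(x)$ to $W$. Then $|\ww(sx)-M_s\ww(x)|\le K\eta$ for $x\in X_{L-qj}$. We iterate this from $\Ocal$ and use Lemma~\ref{lem:linear}(1). This gives $|\vv(x)|\le KL^{2n}\eta$ on $X_{L-qj}$, that is, $\delta(L-qj)\le KL^{2n}\eta$.

Since $\lambda=1$, we have $\delta(qj)\le K2^{q/2}$ for all $q$. Thus, for a constant $K_2\ge1$,
\begin{gather*}
\delta(L)\le\delta(qj)\,\delta(L-qj)\le K_2L^{2n}\big(2^{q/2}\Delta+2^{-q/2}\delta(L)\big).
\end{gather*}
Take the least $q$ with $2^{q/2}\ge2K_2L^{2n}$. As $q=O(\log L)$, we have $qj\le L$ for large $L$. The second term on the right is at most $\delta(L)/2$, so $\delta(L)\le KL^{4n}\Delta$. Hence there is $K_3$ such that
\begin{gather*}
\delta(L)^2\le K_3L^{8n}\delta(2L)\qquad\text{for all large $L$}.
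\end{gather*}
In terms of $u(L)=\delta(L)/(K_3(2L)^{8n})$, this reads $u(2L)\ge u(L)^2$. If $u(L)>1$ for some large $L$, then $u(2^iL)\ge u(L)^{2^i}$ for all $i$, which contradicts $\lambda=1$. So $\delta(L)=O(L^{8n})$.

An element $\gamma$ is determined by the $n$ vectors $\vv(\gamma x_i)\in\ZZ^{2n}$. Hence $S^L$ has $O(L^{16n^3})$ elements. By Gromov's theorem \cite{gromov}, a group of polynomial growth is virtually nilpotent. Its Hirsch length is at most its degree of growth \cite{bass}.
\end{proof}

\subsection{Subgroups with exponential degree growth}\label{sec:exp}

We now study rescaled limits of elements of $H$.

\begin{Lemma}\label{lem:limit}
Let $\gamma_i\in H$ and $R_i\to\infty$ satisfy $\|\gamma_i^{\pm1}\|=O(R_i)$. After passing to a subsequence, there are linear maps $\pi,\pi^*\colon V\to V$ preserving $\Mcal$ such that
\begin{gather}\label{eq:conv}
R_i^{-1}\gamma_iw_i\to\pi w,\qquad R_i^{-1}\gamma_i^{-1}w_i\to\pi^*w\qquad\text{whenever $w_i\to w$ in $\Mcal$}.
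\end{gather}
They satisfy $\la\pi w,w'\ra=\la w,\pi^*w'\ra$ and $\la\pi w,\pi w'\ra=0$. In particular, $\dim\pi(V)\le2n$.
\end{Lemma}

\begin{proof}
By Theorem~\ref{thm:cone}(1) and a diagonal argument, we may assume that $R_i^{-1}\gamma_i^{\pm1}x$ converges to an element $x^\pm\in\Mcal$ for every $x\in\Xcal$. If $w_i\to w$, then
\begin{gather*}
(R_i^{-1}\gamma_i^{\pm1}w_i)(x)=\la w_i,R_i^{-1}\gamma_i^{\mp1}x\ra\to\la w,x^\mp\ra
\end{gather*}
by Theorem~\ref{thm:cone}(2). The limit is linear in $w$, and this defines $\pi$ and $\pi^*$. The two identities follow from the invariance and continuity of the form. The last assertion follows from Theorem~\ref{thm:cone}(3).
\end{proof}

Let $\Pi$ be the set of all maps $\pi$ obtained in this way. By \eqref{eq:conv}, it is closed under composition, under $\pi\mapsto\pi^*$, and under multiplication by $H$ on both sides. The \emph{limit set} $\Lambda\subset\Mcal$ is the closure of $\bigcup_{\pi\in\Pi}\pi(\Mcal)$. It is $H$-invariant. Let $E$ be its span, let $E^\perp$ be the orthogonal space in $V$, and put $\bar E=E/(E\cap E^\perp)$. The form is nondegenerate on $\bar E$. We note two facts:
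\begin{gather}\label{eq:perp}
\pi(E^\perp)=0\quad(\pi\in\Pi),\qquad\text{every $H$-fixed point of $\Mcal$ lies in $E^\perp$}.
\end{gather}
The first follows from $(\pi w)(x)=\la w,\pi^*x\ra$. For the second, if $z$ is fixed, then $\pi^*z=0$ by \eqref{eq:conv}, so $\la\pi w,z\ra=0$ for all $w$. In particular, each $\pi\in\Pi$ acts on $\bar E$.

\begin{Lemma}\label{lem:two}
If $\lambda>1$, then one of the following holds.
\begin{enumerate}
\item[$(i)$] There are $\pi\in\Pi$ and $0\ne w\in\Mcal$ with $\pi w=w$.
\item[$(ii)$] There is $z\in\Lambda$ with $N(z)=1$ such that $Hz$ is compatible and, for each $j\ge1$, some $\alpha\in S^j$ satisfies $N(\alpha z)\le\lambda^{-j}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $\rho(L)=\delta(L)/\lambda^L\ge1$.

Suppose that $\rho\le K$. For each $L$, choose $s_1,\dots,s_L\in S$ and $w_0\in\Mcal$ with $N(w_0)=1$ and $N(s_L\cdots s_1w_0)=\delta(L)$. The points $w_l=\lambda^{-l}s_l\cdots s_1w_0$ then satisfy $K^{-1}\le N(w_l)\le K$ for $l\le L$. By compactness, there is an infinite sequence $(s_l)$, together with a point $w_0$, for which these bounds hold for all $l$. Choose $l_1<l_2<\cdots$ such that $l_{i+1}-l_i\to\infty$ and $w_{l_i}$ converges to some $w\ne0$. Apply Lemma~\ref{lem:limit} to $\gamma_i=s_{l_{i+1}}\cdots s_{l_i+1}$ and $R_i=\lambda^{l_{i+1}-l_i}$. Since $R_i^{-1}\gamma_iw_{l_i}=w_{l_{i+1}}$, we get (i).

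Suppose that $\rho$ is unbounded. As $\rho(L)^{1/L}\to1$, the function $\rho(L)e^{-L/i}$ attains a maximum $m_i$ at some $L_i$. We have $m_i\to\infty$ and $L_i\to\infty$. Put $R_i=\delta(L_i)$. The maximality gives
\begin{gather}\label{eq:peak}
\delta(L_i-j)\le\lambda^{-j}R_i\quad(0\le j\le L_i),\qquad
\frac{\delta(2L_i)}{R_i^2}=\frac{\rho(2L_i)}{\rho(L_i)^2}\le\frac1{m_i}.
\end{gather}
Choose $\gamma_i\in S^{L_i}$ and $w_i\in\Mcal$ with $N(w_i)=1$ and $N(\gamma_iw_i)=R_i$. By Lemma~\ref{lem:limit}, a subsequence of $R_i^{-1}\gamma_iw_i$ converges to some $z\in\Lambda$ with $N(z)=1$. For $\alpha\in S^l$, we have
\begin{gather*}
R_i^{-2}\la\alpha\gamma_iw_i,\gamma_iw_i\ra=R_i^{-2}\la\gamma_i^{-1}\alpha\gamma_iw_i,w_i\ra\le KR_i^{-2}\delta(2L_i+l)\le K\delta(l)/m_i.
\end{gather*}
Hence $\la\alpha z,z\ra=0$, so $Hz$ is compatible. Given $j$, there is $\alpha\in S^j$ such that $\alpha\gamma_i\in S^{L_i-j}$ for infinitely many $i$ in the subsequence. Then \eqref{eq:peak} gives $N(\alpha z)\le\lambda^{-j}$.
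\end{proof}

The next proposition is the place where free subgroups appear.

\begin{Proposition}\label{pr:pingpong}
Suppose that some element of $\Pi$ is nonzero on $\bar E$, and that $H$ has no nonabelian free subgroup. Then there is a compatible set $A\subset\Lambda$, not contained in $E^\perp$, whose stabilizer has index at most $4n$ in $H$.
\end{Proposition}

\begin{proof}
Call a subspace of $\bar E$ \emph{admissible} if it is totally isotropic and spanned by images of elements of $\Lambda$. By Theorem~\ref{thm:cone}(3), its dimension is at most $2n$. It suffices to find a nonzero admissible subspace whose $H$-orbit has at most $4n$ elements. Indeed, we can then take for $A$ its preimage in $\Lambda$.

\emph{Step 1: limits of minimal rank.} For $\pi\in\Pi$, let $Z_\pi\subset\bar E$ be the image of $\pi$ acting on $\bar E$. It is admissible. We have $\dim Z_\pi=\dim Z_{\pi^*}$, and the kernel of $\pi$ on $\bar E$ is the orthogonal space of $Z_{\pi^*}$. Let $r$ be the least positive value of $\dim Z_\pi$. The pairing between $Z_\pi$ and $Z_{\pi'}$ has rank $\dim Z_{\pi^*\pi'}$. Hence, if both spaces have dimension $r$, \emph{this pairing is zero or perfect}.

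Choose $\pi_0$ with $\dim Z_{\pi_0}=r$. If the $H$-translates of $Z_{\pi_0^*}$ are pairwise orthogonal, their sum is an invariant admissible subspace, and we are done. Otherwise, $\pi=\pi_0\alpha\pi_0^*$ is nonzero on $\bar E$ for some $\alpha\in H$. By minimality,
\begin{gather*}
Z_\pi=Z_{\pi^*}=Z_{\pi_0}=:Z.
\end{gather*}
By \eqref{eq:perp}, the map $\pi_0\colon E\to E$ factors through $\bar E$. So $\pi(E)$ and $\pi^*(E)$ have dimension at most $r$. It follows that \emph{both project isomorphically onto $Z$}. Fix sequences $\gamma_i$, $R_i$ which define $\pi$.

Consider the graph whose vertices are the subspaces $\alpha Z$ $(\alpha\in H)$, two of them being adjacent if they are not orthogonal. It has no loops, and $H$ is transitive on its vertices. If there is no edge, we are done as before. So we assume that every vertex has a neighbor. The graph has the following property:
\begin{gather}\label{eq:contract}
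\text{if $Y$ and $Y'$ are neighbors of $Z$, then $\gamma_iY$ is adjacent to $Y'$ for all large $i$.}
\end{gather}
Here $Y=Y'$ is allowed. Indeed, $Y$ pairs perfectly with $Z_{\pi^*}$, so $\pi(Y)=Z$. Thus $\la\pi y,y'\ra\ne0$ for some $y\in Y$ and $y'\in Y'$. This number is the limit of $R_i^{-1}\la\gamma_iy,y'\ra$.

\emph{Step 2: the graph has no triangle.} Suppose that $Z,Y,Y'$ are pairwise adjacent. By \eqref{eq:contract}, so are $Y,Y',\gamma_iY,\gamma_iY'$ for a large $i$. Write these four vertices as $Z_l=\alpha_lZ$ $(1\le l\le4)$. Keeping the $\alpha_l$ fixed, we put
\begin{gather*}
h_{1,i}=\alpha_1\gamma_i\alpha_2^{-1},\qquad h_{2,i}=h_{1,i}^{-1},\qquad
h_{3,i}=\alpha_3\gamma_i\alpha_4^{-1},\qquad h_{4,i}=h_{3,i}^{-1}.
\end{gather*}
Let $l\mapsto\bar l$ be the permutation $(1\,2)(3\,4)$. The maps $R_i^{-1}h_{l,i}$ converge, in the sense of \eqref{eq:conv}, to some $\pi_l\in\Pi$ with $\pi_l^*=\pi_{\bar l}$. The space $\pi_l(E)$ projects isomorphically onto $Z_l$.

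The group $H$ acts on the compact space $\Lambda_1=\{z\in\Lambda\mid N(z)=1\}$ by $z\mapsto\gamma z/N(\gamma z)$. The sets $P_l=\pi_l(E)\cap\Lambda_1$ are nonempty and compact. They are disjoint, because the $Z_l$ are totally isotropic and any two of them pair perfectly. If $m\ne\bar l$, then $Z_m$ pairs perfectly with $Z_{\pi_l^*}=Z_{\bar l}$, so $\pi_l$ has no zero on $P_m$.

Choose disjoint compact neighborhoods $U_m$ of $P_m$ in $\Lambda_1$ such that $\pi_l$ has no zero on $U_m$ for $m\ne\bar l$. After normalization, $\pi_l$ maps such a set $U_m$ into $P_l$. By \eqref{eq:conv} and compactness, we have for large $i$
\begin{gather*}
h_{l,i}(U_m)\subset U_l\qquad(m\ne\bar l).
\end{gather*}
Hence a nonempty reduced word $h_{l_1,i}\cdots h_{l_q,i}$ maps $U_m$ into $U_{l_1}$ for $m\notin\{l_1,\bar l_q\}$, and it is not the identity. So $h_{1,i}$ and $h_{3,i}$ generate a free group of rank two. This contradicts the assumption.

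\emph{Step 3: a finite orbit.} For a vertex $Y$, let $T(Y)$ be the sum of its neighbors. By Step 2, it is a nonzero admissible subspace. Its dimension is finite and independent of $Y$.

Let $Y$ be a neighbor of $Z$. Finitely many neighbors of $Z$ span $T(Z)$. By \eqref{eq:contract}, they are all adjacent to $\gamma_iY$ for large $i$. Comparing dimensions, we get $\gamma_iT(Y)=T(Z)$ for large $i$. It follows that $T(Y)=T(Y')$ for any two neighbors $Y,Y'$ of $Z$. By transitivity, the same holds for any two vertices with a common neighbor. So $T$ takes at most two values on each connected component.

Finally, take vertices $Y_1,\dots,Y_q$ in different components, and take $z_a\in\Lambda$ whose image is a nonzero element of $Y_a$. The set $\{z_1,\dots,z_q\}$ is compatible. It is linearly independent, since a neighbor of $Y_a$ is orthogonal to $z_b$ exactly when $b\ne a$. Theorem~\ref{thm:cone}(3) gives $q\le2n$. Thus the orbit of $T(Z)$ has at most $4n$ elements.
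\end{proof}

\begin{Corollary}\label{cor:step}
Suppose that $\lambda>1$ and that $H$ has no nonabelian free subgroup. Let $A_0\subset\Mcal$ be a compatible set which is fixed pointwise by $H$. Then a subgroup of index at most $4n$ in $H$ preserves a compatible set whose span strictly contains that of $A_0$.
\end{Corollary}

\begin{proof}
By \eqref{eq:perp}, we have $A_0\subset E^\perp$. So $A_0\cup A$ is compatible for every compatible $A\subset\Lambda$. It suffices to find such an $A$, not contained in the span of $A_0$, whose stabilizer has index at most $4n$.

In case (ii) of Lemma~\ref{lem:two}, we take $A=Hz$. The point $z$ is not fixed by $H$, so it is not in the span of $A_0$. In case (i), we have $w=\pi w\in\Lambda$, and $w\notin E^\perp$ by \eqref{eq:perp}. Thus $\pi$ is nonzero on $\bar E$, and Proposition~\ref{pr:pingpong} provides $A$.
\end{proof}

\subsection{The Tits alternative}

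We say that a group is \emph{$c$-solvable} if it has a solvable subgroup whose index and derived length are at most $c$. We use the following known facts.
\begin{enumerate}
\item[(a)] If all finitely generated subgroups of a group are $c$-solvable, then so is the group. (Each finitely generated subgroup has a finite nonempty set of suitable subgroups. Take a point of the inverse limit of these sets.)
\item[(b)] An extension of a $c$-solvable group by a $c$-solvable group is $c'$-solvable, where $c'$ depends only on $c$. (Divide by the solvable radical of the normal subgroup, which leaves a normal subgroup of bounded order. Then pass to its centralizer.)
\item[(c)] A subgroup of $GL_m(\RR)$ without nonabelian free subgroups is $c$-solvable, where $c$ depends only on $m$. This is Tits' theorem \cite{tits}, combined with the classical bounds on the index and the derived length \cite[Chapters 3 and 10]{wehrfritz}.
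\item[(d)] The orders of the finite groups of automorphisms of $\QQ(x_1,\dots,x_n)$ are bounded in terms of $n$. This is \cite[Theorem~1.4]{ps}, whose hypothesis on the boundedness of Fano varieties was proved in \cite{birkar}.
\end{enumerate}

We can now prove our main result.

\begin{Theorem}\label{thm:main}
For each $n$, there is a constant $c(n)$ with the following property. For any skew-symmetrizable integer $n\times n$ matrix $B$, every subgroup of $\Gamma(B)$ either contains a nonabelian free group or is $c(n)$-solvable.
\end{Theorem}

\begin{proof}
We prove the following claim by descending induction on $d$. \emph{There is a constant $c_d$, depending only on $n$ and $d$, such that a subgroup $H\subset\Gamma(B)$ is $c_d$-solvable if it has no nonabelian free subgroup and fixes pointwise a compatible set whose span has dimension at least $d$.} For $d=2n+1$, the claim is vacuous by Theorem~\ref{thm:cone}(3). For $d=0$, it is the theorem.

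Let $d\le2n$. By (a), we may assume that $H$ is finitely generated, so that $\lambda$ is defined.

Suppose that $\lambda=1$. By Proposition~\ref{pr:poly}, $H$ has a torsion-free nilpotent normal subgroup $H_1$ of finite index and of Hirsch length at most $16n^3$. The group $H$ acts on the Lie algebra of the Mal'cev completion of $H_1$. This algebra has dimension at most $16n^3$, so (c) applies to the image. The kernel is the centralizer $C$ of $H_1$. Since $C\cap H_1$ is central and of finite index in $C$, the commutator subgroup of $C$ is finite by Schur's theorem. Its order is bounded by (d). By (b), $H$ is $c$-solvable for some $c$ depending only on $n$.

Suppose that $\lambda>1$. By Corollary~\ref{cor:step}, a subgroup $H_0$ of index at most $4n$ preserves a compatible set whose span has dimension between $d+1$ and $2n$. Consider the linear action of $H_0$ on this span. Its kernel is $c_{d+1}$-solvable by the inductive assumption. Its image has no nonabelian free subgroup, because such a subgroup would lift to $H_0$. So (c) applies to the image, and (b) proves the claim.
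\end{proof}

\subsection{Examples}

We illustrate the cone $\Mcal$ in two familiar cases.

Let $B=\left[\begin{smallmatrix}0&b\\-b&0\end{smallmatrix}\right]$ with $b\ge2$. The cluster variables $x_m$ $(m\in\ZZ)$ satisfy $x_{m-1}x_{m+1}=x_m^b+1$, and $\Gamma(B)$ is generated by the shift $\gamma\colon x_m\mapsto x_{m+1}$. For $l\ne m$, we have $\la x_l,x_m\ra=u_{|l-m|-1}$, where $u_0=0$, $u_1=1$ and $u_{j+1}=bu_j-u_{j-1}$. If $b=2$, the degree grows linearly. The only new ray of $\Mcal$ consists of the constant functions, and $\gamma^m/m$ converges to an operator of square zero. If $b>2$, then $\lambda+\lambda^{-1}=b$. There are two new rays, spanned by the eigenvectors $x_l\mapsto\lambda^{\pm l}$ of $\gamma$. Each of them is an invariant compatible set as in Corollary~\ref{cor:step}.

Let $B$ be the exchange matrix of the once-punctured torus. The cluster variables correspond to the primitive vectors $\pm p\in\ZZ^2$, and the pairing is the intersection number $[\,|\det(p,q)|-1]_+$ of the arcs. The new points of $\Mcal$ are the functions $q\mapsto|\det(p,q)|$ for $p\in\RR^2$, that is, the compactly supported measured laminations. For $H=PSL_2(\ZZ)$, the graph in the proof of Proposition~\ref{pr:pingpong} is complete, and Step 2 is the usual construction of a Schottky group.

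\section{Further properties of subgroups}\label{sec4}

\subsection{Loxodromic elements}

We call $\gamma\in\Gamma(B)$ \emph{loxodromic} if $\lim_m\|\gamma^m\|^{1/m}>1$. By \eqref{eq:p1} and \eqref{eq:deg}, this means that, for some $x\in\Xcal$ and some $t$, the degrees of the polynomials $F_{\gamma^mx;t}$ have positive exponential growth rate.

\begin{Theorem}\label{thm:lox}
A finitely generated subgroup of $\Gamma(B)$ without loxodromic elements is virtually nilpotent. Its elements of word length at most $L$ have degree $O(L^{8n})$.
\end{Theorem}

\begin{proof}
By Proposition~\ref{pr:poly}, it suffices to find a loxodromic element in a finitely generated subgroup $H$ with $\lambda>1$. We use Lemma~\ref{lem:two}.

In case (i), the map $\pi$ has finite rank. Replacing it by a power, we may assume that it is injective on $\pi(V)$. Let $\gamma_i$, $R_i$ define $\pi$. The set $P=\{z\in\pi(V)\cap\Mcal\mid N(z)=1\}$ is compact and contains $w/N(w)$. Choose a compact neighborhood $U$ of $P$ in $\{z\in\Mcal\mid N(z)=1\}$ on which $\pi$ has no zero. After normalization, $\pi$ maps $U$ into $P$. By \eqref{eq:conv}, for large $i$, the element $\gamma_i$ maps the cone over $U$ into itself and multiplies $N$ there by at least $2$. So $\gamma_i$ is loxodromic.

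In case (ii), $H$ acts on the finite-dimensional span $V'$ of $Hz$. Any norm on $V'$ is comparable to $N$ on $V'\cap\Mcal$, by compactness. Since $S=S^{-1}$, the inequalities $N(\alpha z)\le\lambda^{-j}$ show that the joint spectral radius of $S$ on $V'$ is at least $\lambda$. By the theorem of Berger and Wang \cite{bw}, it equals the supremum of the $L$th roots of the spectral radii of the elements of $S^L$, taken over all $L$. Hence some $\gamma\in H$ has spectral radius greater than $1$ on $V'$. As $V'$ has a basis contained in $\Mcal$, this element is loxodromic.
\end{proof}

\subsection{Amenable and torsion subgroups}

\begin{Corollary}
Every amenable subgroup of $\Gamma(B)$ is virtually solvable, and every torsion subgroup is finite. Every finitely generated subgroup has polynomial or exponential word growth.
\end{Corollary}

\begin{proof}
Amenable groups, torsion groups and groups of subexponential word growth have no nonabelian free subgroups. By Theorem~\ref{thm:main}, such subgroups of $\Gamma(B)$ are virtually solvable. A virtually solvable torsion group is locally finite, so it is finite by (d). A finitely generated virtually solvable group has polynomial or exponential growth by the Milnor--Wolf theorem.
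\end{proof}

Solvable subgroups of mapping class groups are virtually abelian \cite{blm}. Our argument does not decide whether this is true in every cluster modular group.

\begin{thebibliography}{99}\small\itemsep=0pt
\bibitem{ams} Abels H., Margulis G.A., Soifer G.A., Semigroups containing proximal linear maps, \emph{Israel J. Math.} \textbf{91} (1995).
\bibitem{ass} Assem I., Schiffler R., Shramchenko V., Cluster automorphisms, \emph{Proc. Lond. Math. Soc.} \textbf{104} (2012).
\bibitem{bass} Bass H., The degree of polynomial growth of finitely generated nilpotent groups, \emph{Proc. London Math. Soc.} \textbf{25} (1972).
\bibitem{bw} Berger M.A., Wang Y., Bounded semigroups of matrices, \emph{Linear Algebra Appl.} \textbf{166} (1992).
\bibitem{birkar} Birkar C., Singularities of linear systems and boundedness of Fano varieties, \emph{Ann. of Math.} \textbf{193} (2021).
\bibitem{blm} Birman J.S., Lubotzky A., McCarthy J., Abelian and solvable subgroups of the mapping class groups, \emph{Duke Math. J.} \textbf{50} (1983).
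\bibitem{cantat} Cantat S., Sur les groupes de transformations birationnelles des surfaces, \emph{Ann. of Math.} \textbf{174} (2011).
\bibitem{cao} Cao P., $F$-invariant in cluster algebras, arXiv:2306.11438.
\bibitem{cl} Cao P., Li F., The enough $g$-pairs property and denominator vectors of cluster algebras, \emph{Math. Ann.} \textbf{377} (2020), arXiv:1803.05281.
\bibitem{flp} Fathi A., Laudenbach F., Po\'enaru V., Travaux de Thurston sur les surfaces, \emph{Ast\'erisque} \textbf{66--67} (1979).
\bibitem{fg09} Fock V.V., Goncharov A.B., Cluster ensembles, quantization and the dilogarithm, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{42} (2009).
\bibitem{fzi} Fomin S., Zelevinsky A., Cluster algebras. I. Foundations, \emph{J. Amer. Math. Soc.} \textbf{15} (2002).
\bibitem{fziv} Fomin S., Zelevinsky A., Cluster algebras. IV. Coefficients, \emph{Compos. Math.} \textbf{143} (2007).
\bibitem{fraser} Fraser C., Braid group symmetries of Grassmannian cluster algebras, \emph{Selecta Math.} \textbf{26} (2020).
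\bibitem{fug} Fu C., Gyoda Y., Compatibility degree of cluster complexes, \emph{Ann. Inst. Fourier} \textbf{74} (2024), arXiv:1911.07193.
\bibitem{fg} Fujiwara S., Gyoda Y., Duality between final-seed and initial-seed mutations in cluster algebras, \emph{SIGMA} \textbf{15} (2019), 040, arXiv:1808.02156.
\bibitem{gromov} Gromov M., Groups of polynomial growth and expanding maps, \emph{Publ. Math. IH\'ES} \textbf{53} (1981).
\bibitem{ghkk} Gross M., Hacking P., Keel S., Kontsevich M., Canonical bases for cluster algebras, \emph{J. Amer. Math. Soc.} \textbf{31} (2018).
\bibitem{iio} Inoue R., Ishibashi T., Oya H., Cluster realizations of Weyl groups and higher Teichm\"uller theory, \emph{Selecta Math.} \textbf{27} (2021).
\bibitem{ish19} Ishibashi T., On a Nielsen--Thurston classification theory for cluster modular groups, \emph{Ann. Inst. Fourier} \textbf{69} (2019).
\bibitem{ish26} Ishibashi T., Fixed point theorem for cluster modular groups, arXiv:2603.14338.
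\bibitem{ik} Ishibashi T., Kano S., Algebraic entropy of sign-stable mutation loops, \emph{Geom. Dedicata} \textbf{214} (2021), arXiv:1911.07587.
\bibitem{ivanov} Ivanov N.V., Subgroups of Teichm\"uller modular groups, \emph{Transl. Math. Monogr.}, Vol.~115, Amer. Math. Soc., 1992.
\bibitem{mccarthy} McCarthy J., A ``Tits-alternative'' for subgroups of surface mapping class groups, \emph{Trans. Amer. Math. Soc.} \textbf{291} (1985).
\bibitem{ps} Prokhorov Yu., Shramov C., Jordan property for groups of birational selfmaps, \emph{Compos. Math.} \textbf{150} (2014).
\bibitem{tits} Tits J., Free subgroups in linear groups, \emph{J. Algebra} \textbf{20} (1972).
\bibitem{wehrfritz} Wehrfritz B.A.F., Infinite linear groups, Springer, 1973.
\end{thebibliography}

\end{document}
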